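\documentclass[12pt]{amsart}
\usepackage{amssymb}

\def\opn#1#2{\def#1{\operatorname{#2}}}
\opn\SL{SL} \opn\SO{SO} \opn\Ad{Ad} \opn\id{id} \opn\tr{tr}
\opn\eu{eu} \opn\Ker{Ker} \opn\Img{Im} \opn\diag{diag}

\def\ZZ{{\mathbb Z}}
\def\QQ{{\mathbb Q}}
\def\RR{{\mathbb R}}
\def\CC{{\mathbb C}}
\def\PP{{\mathbb P}}
\def\cH{{\mathcal H}}
\def\cO{{\mathcal O}}
\def\cD{{\mathcal D}}
\def\BG{B\Gamma^+}
\def\FG{B\overline\Gamma}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{theorem}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}

\begin{document}

\title[Real analytic foliations]
{Real analytic foliations of\\ codimension greater than one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Thurston's existence theorem for foliations of codimension at least
two on closed manifolds holds in the real analytic class. In
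particular, every plane field of codimension at least two with
trivial normal bundle is homotopic to an analytic foliation. So is
every oriented field of $2$-planes on a closed oriented manifold of
dimension at least four.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}
In 1974 Thurston \cite{T2} reduced the existence of smooth
foliations of codimension $q\ge2$ on closed manifolds to homotopy
theory. He deduced that a plane field of such codimension is
homotopic to a foliation if its normal bundle is trivial, or if its
planes have dimension two. Later treatments include
\cite{EM2,MV,Me}. These constructions fill holes by means of flat
functions and compactly supported diffeomorphisms, so they do not
give real analytic foliations.

Analyticity can be a real restriction. By Haefliger \cite{H1}, a
closed manifold with finite fundamental group has no analytic
foliation of codimension one. (See \cite{KMM} for recent work in
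that codimension.) On open manifolds Haefliger's classification
\cite{H2,H3} covers the analytic class. He also showed that the
classifying space of framed analytic structures of codimension $q$
is $(q-1)$-connected. For closed manifolds and $q\ge2$ it has, to
our knowledge, remained open whether analyticity brings new
obstructions, even when the normal bundle is trivial. Below we prove
the analytic versions of Thurston's theorem and of its two
consequences, the second one in the oriented case.

Two things in the smooth theory need a replacement. The first is the
filling of holes. We fill them with pullbacks of one-dimensional
foliations. These have no integrability condition and can be made
analytic by approximation.

The second is the perfectness of compactly supported diffeomorphism
groups, which removes the last obstruction for $2$-plane fields.
Here we use an idea of Gubeladze and Mushkudiani \cite{GM}. To write
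an automorphism of a power series ring as a commutator, they give
the two unknown factors scalar linear parts $b$ and $c$. The higher
coefficients then enter the equations with multipliers $b^j-1$ and
$c^j-1$, up to units, and can be determined as soon as these two
generate the unit ideal. Both halves of this idea are used in
Section \ref{two}. An analytic family cannot be made constant near a
parameter value, and we remove its higher order terms by scaling,
one coefficient at a time. What is left is an element of an unknown
abelian group. Scaling by an integer $b$ shows that it is killed by
$b^2-1$, and the scalars $2$ and $3$ together show that it is zero.

\subsection{Main results}
Let $\Gamma_q$ be the groupoid of germs of analytic diffeomorphisms
of $\RR^q$, with the sheaf topology. A \emph{Haefliger structure}
$\cH$ on a manifold $M$ is given by an open cover $\{U_i\}$, smooth
maps $\varphi_i:U_i\to\RR^q$, and a continuous cocycle
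$\gamma_{ij}:U_i\cap U_j\to\Gamma_q$, where the germ
$\gamma_{ij}(x)$ sends $\varphi_j(x)$ to $\varphi_i(x)$. Thus the
transition maps are always analytic. The derivatives of the
$\gamma_{ij}$ define the normal bundle $\nu\cH$, and those of the
$\varphi_i$ define a homomorphism $d\cH:TM\to\nu\cH$. We call $\cH$
\emph{regular} if $d\cH$ is onto. If, moreover, the $\varphi_i$ are
analytic, then $\cH$ is an analytic foliation.

A \emph{formal foliation} is a pair $(\cH,A)$ where $A:TM\to\nu\cH$
is an epimorphism. A homotopy of such pairs is a Haefliger structure
on $M\times[0,1]$ with a continuous family of epimorphisms on the
slices. A regular structure is identified with the pair
$(\cH,d\cH)$.

\begin{theorem}\label{main}
Let $M$ be a closed analytic manifold of dimension $m\ge q\ge2$.
Every formal foliation $(\cH,A)$ of codimension $q$ on $M$ is
homotopic to an analytic foliation. In particular, $\Ker A$ is
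homotopic to the tangent plane field of an analytic foliation.
\end{theorem}

Let $\BG_q$ be the classifying space of the groupoid of orientation
preserving analytic germs. Let $\FG_q$ be the homotopy fibre of the
normal bundle map $\BG_q\to B\SO(q)$. It classifies Haefliger
structures with framed normal bundle \cite{H3}.

\begin{theorem}\label{Main}
Let $q\ge2$.

(a) On a closed analytic manifold, every plane field of codimension
$q$ with trivial normal bundle is homotopic to an analytic
foliation.

(b) The space $\FG_q$ is $q$-connected.
\end{theorem}

\begin{theorem}\label{MAIN}
On a closed oriented analytic manifold of dimension at least $4$,
every oriented field of $2$-planes is homotopic to an analytic
foliation.
\end{theorem}

For example, every sphere $S^{4k+3}$, $k\ge1$, has analytic
foliations of dimension two and of codimension two, and $S^7$ has
analytic foliations of every codimension except one. All three
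theorems fail in codimension one: $S^3$ has no analytic foliation by
surfaces, and $\FG_1$ is not simply connected \cite{H1,H3}.

\

\noindent\emph{Convention}. Analytic means real analytic, and maps
are $C^\infty$ unless stated otherwise. Homology has integer
coefficients. The homology of a group is that of the discrete group.
We use freely that smooth maps and vector fields on analytic
manifolds can be $C^1$-approximated on compact sets by analytic ones
\cite{Gr}.

\section{Wrinkles}\label{wrinkles}

Consider a map of the form $(y,z,x)\mapsto(y,f(y,z,x))$, where $y$
ranges over a manifold, $z\in\RR$ and $x\in\RR^{m-q}$. Its
\emph{membrane} is the set $\{\partial_xf=0,\ \partial_zf\le0\}$.
Off the membrane the map is a submersion. If the membrane is
compact, a \emph{regularized differential} is an epimorphism
\begin{equation}\label{reg}
(dy,\ df+a\,dz),
\end{equation}
where $a$ is a compactly supported function such that
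$\partial_zf+a>0$ wherever $\partial_xf=0$. Such functions form a
convex set, and there is one supported in any given neighborhood of
the membrane.

Let $Q$ be a nondegenerate quadratic form on $\RR^{m-q}$. The map
$$
w_j(y,z,x)=\big(y,\ z^3+3(|y|^2-1)z+Q(x)\big),\quad y\in\RR^j,
$$
has the membrane $D_j=\{x=0,\ |y|^2+z^2\le1\}$. A map $\varphi$ from
an $m$-manifold to $\RR^q$ has a \emph{wrinkle} on an open set $O$
if $\varphi\circ e=\iota\circ w_{q-1}$ for some $Q$. Here $e$ is a
diffeomorphism of a neighborhood of $D_{q-1}$ onto $O$, and $\iota$
is a local diffeomorphism. A \emph{round wrinkle} is defined in the
same way, with $\id_S\times w_{q-2}$ and $S\times D_{q-2}$ in place
of $w_{q-1}$ and $D_{q-1}$, where $S=\RR/4\ZZ$. Neither $e$ nor
$\iota$ is assumed analytic.

We use the following theorem of Eliashberg and Mishachev
\cite[Theorem 1.5A]{EM1}.

\medskip

\noindent{\bf(W)} \emph{Let $\Delta$ be an $m$-simplex, $m\ge q$.
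Let $\varphi:\Delta\to\RR^q$ be a map and $A:T\Delta\to\RR^q$ an
epimorphism equal to $d\varphi$ near $\partial\Delta$. Then
$(\varphi,A)$ is homotopic, relative to a neighborhood of
$\partial\Delta$, to a pair $(\varphi',A')$ where $\varphi'$ is a
submersion apart from finitely many wrinkles on disjoint open
subsets of the interior, and $A'$ is its regularized differential.}

\medskip

The passage to a model with a circle factor follows \cite{T2,EM2}.
We include a proof in the form we need.

\begin{lemma}\label{round}
Let $q\ge2$ and let $\varphi$ have a wrinkle on $O$. There is a
homotopy, compactly supported in $O$, from $\varphi$ to a map which
is a submersion on $O$ apart from one round wrinkle. It is covered
by a compactly supported homotopy of epimorphisms between the
regularized differentials.
\end{lemma}

\begin{proof}
We work with $w=w_{q-1}$ on a neighborhood $W$ of $D=D_{q-1}$.
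Choose $\varepsilon>0$ so that $W$ contains the closed
$3\varepsilon$-neighborhood of $D$. Write $y=(t,y')$. For small
$\delta>0$ choose $\rho:S\to\RR$ with $\rho=1-t^2$ for
$|t|\le1+2\delta$ and $-5\delta\le\rho<0$ for $t\notin[-1,1]$. On
$S\times\RR^{m-1}$ put
$$
w_\rho(t,y',z,x)=(t,y',f),\qquad f=z^3+3(|y'|^2-\rho(t))z+Q(x),
$$
and let $K=D\cup(S\times0)$.

\

\noindent\emph{Step 1.} We find a neighborhood $\Omega$ of $K$,
independent of $\delta$, an embedding $e:\Omega\to W$ and a local
diffeomorphism $\iota$ such that $w\circ e=\iota\circ w_\rho$. Both
$e$ and $\iota$ will be the identity for $|t|\le1+\delta$.

For $t\notin[-1,1]$ we have $\partial_zf>0$. So $(t,y',f,x)$ are
coordinates there, and in them $w_\rho$ forgets $x$. Also
$|z|^3\le|f|+|Q(x)|$. Hence there is $\varepsilon'>0$, independent
of $\delta$, for which the boxes
$$
|y'|,\ |f|,\ |x|\le\varepsilon'
$$
over $1<|t|\le1+2\delta$ lie in the $\varepsilon$-neighborhood of
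$D$. Take $\Omega$ so small that it lies in this neighborhood over
$[-1,1]$, and in the boxes of half the size over the rest of $S$.

Join the points $t=\pm(1+2\delta)$ of the $t$-axis by an embedded
arc in $W\cap\{x=0\}$. The arc leaves along the $t$-axis and passes
around the $\varepsilon$-neighborhood of $D$. Along it, $w$ is a
submersion whose restriction to $\{x=0\}$ is an orientation
preserving local diffeomorphism. So the coordinates $(t,y',f,x)$ at
the two ends extend to a thin tube around the arc, in such a way
that $w$ is the map forgetting $x$ followed by a local
diffeomorphism. Here $t$ runs over the remaining part of $S$.

This defines $e$ and $\iota$ on a thin tube over that part, and as
the identity for $|t|\le1+2\delta$. Now precompose them with the
homotheties of ratio $\lambda(t)\in(0,1]$ in the variables
$(y',f,x)$ and $(y',f)$, respectively. Take $\lambda=1$ for
$|t|\le1+\delta$ and $\lambda$ very small outside
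$|t|<1+3\delta/2$. The resulting maps are defined on the whole boxes
and have the required properties.

\

\noindent\emph{Step 2.} Fix a function $\beta$ with compact support
in $\Omega$, equal to $1$ on an open neighborhood $\Omega'$ of $K$,
and independent of $\delta$. Put
$$
f_s=f-18s\delta\beta z,\qquad 0\le s\le1.
$$
On the compact set $\operatorname{supp}\beta\setminus\Omega'$ the
vector $(\partial_xf,\partial_zf)$ stays away from
$0\times(-\infty,0]$, uniformly in $\delta$, because
$\rho\le\max(1-t^2,0)$ on $[-2,2]$. So for small $\delta$ the
membranes of the maps $(t,y',f_s)$ lie in $\Omega'$. These maps are
$O(\delta)$-close to $w_\rho$, so they can be composed with $\iota$
and then with the target chart of the original wrinkle. One function
$a$ in (\ref{reg}) serves for all $s$, and at $s=0,1$ it can be
changed linearly to any other choice.

On $\Omega'$ the final map is $w_r$, where $r=\rho+6\delta>0$. For
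small $\delta$ the set $\Omega'$ contains the whole membrane of
$w_r$. Dividing $y',z,x,f$ by $r^{1/2},r^{1/2},r^{3/4},r^{3/2}$
turns $w_r$ into $\id_S\times w_{q-2}$ and preserves regularized
differentials.
\end{proof}

Now let $w=w_{q-2}=(y,f)$, and let $W\subset\RR^{m-1}$ be a
neighborhood of $D=D_{q-2}$. Choose $g:W\to\RR$ such that $g=-z-2$
near $D$, $g=1$ outside a compact set, and $0$ is a regular value.
Then $U=\{g\le0\}$ is a compact manifold containing $D$ in its
interior. Choose $a$ as in (\ref{reg}), supported in the interior of
the set where $g=-z-2<0$. Put
$$
F_0=(y,f,g):U\to\RR^q,\qquad Y=\partial_g+a\,\partial_f:U\to\RR^q,
$$
where $y,f,g$ also denote the coordinates of $\RR^q$. The composite
of $dF_0$ with the projection onto $\Ker dg$ along $Y$ is
\begin{equation}\label{regY}
(dy,\ df-a\,dg)=(dy,\ df+a\,dz),
\end{equation}
the regularized differential of $w$. So $\Img dF_0+\RR Y=\RR^q$ at
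every point. The next lemma replaces $Y$, which depends on the point
of the source, by a vector field on the target.

\begin{lemma}\label{field}
There exist $\kappa>0$, a map $F:U\to\RR^q$ arbitrarily $C^1$-close
to $F_0$ and equal to it near $\partial U$, and a vector field $Z$
on $\RR^q$ equal to $\partial_g$ for $g\ge-2\kappa$, such that
\begin{equation}\label{span}
\Img dF_p+\RR\big((1-s)Y(p)+sZ(F(p))\big)=\RR^q
\end{equation}
for all $p\in U$ and $s\in[0,1]$.
\end{lemma}

\begin{proof}
Choose $\kappa$ so that $a=0$ for $g\ge-4\kappa$. By the multijet
transversality theorem, a small perturbation of $F_0$ supported in
$\{g<-\kappa\}$ gives a map $F$ with the following property. For
$2\le j\le q+1$, the map
$(p_1,\ldots,p_j)\mapsto(F(p_1),\ldots,F(p_j))$, on tuples of
distinct points of $\{g<-2\kappa\}$, is transverse to the small
diagonal of $(\RR^q)^j$. In other words, if such points have the
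same image and $\xi_1,\ldots,\xi_j$ are covectors, then
\begin{equation}\label{indep}
\xi_i\circ dF_{p_i}=0\ \text{ for all }i\quad\text{and}\quad
\textstyle\sum_i\xi_i=0\qquad\Longrightarrow\qquad
\xi_1=\cdots=\xi_j=0.
\end{equation}

We still have $\Img dF+\RR Y=\RR^q$. So at each critical point $p$
of $F$ there is a unique covector $\xi_p$ with $\xi_p\circ dF_p=0$
and $\xi_p(Y(p))=1$. It depends continuously on $p$, and the
critical set is compact. For $v\in\RR^q$ let $\Xi_v$ be the compact
set of the $\xi_p$ with $F(p)=v$.

If $g(v)>-3\kappa$, then $\partial_g$ is positive on $\Xi_v$. If
$g(v)\le-3\kappa$, then (\ref{indep}) and Carath\'eodory's theorem
show that $0$ is not in the convex hull of $\Xi_v$. So again some
vector is positive on $\Xi_v$. By compactness the same vector is
positive on $\Xi_{v'}$ for all $v'$ near $v$. A partition of unity
now gives $Z$, equal to $\partial_g$ for $g\ge-2\kappa$, with
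$\xi_p(Z(F(p)))>0$ at all critical points. This implies
(\ref{span}).
\end{proof}

The field $Z$ may have zeros. The circle factor turns them into
closed orbits.

\begin{lemma}\label{fill}
Let $\varphi:O\to\RR^q$ be a round wrinkle. The formal foliation
given by $\varphi$ and its regularized differential is homotopic to
a regular Haefliger structure, by a homotopy with compact support in
$O$.
\end{lemma}

\begin{proof}
We may assume $O=S\times W$ and $\varphi=\iota\circ(\id_S\times w)$,
where $\iota:T\to\RR^q$ is a local diffeomorphism and
$T\subset S\times\RR^{q-1}$ is open. Give $T$ the analytic structure
for which $\iota$ is analytic, and give $T\times\RR$ the product
structure. Take $F$ and $Z$ from Lemma \ref{field}. Let $\chi(g)$ be
a nonnegative function, equal to $1$ for $g\le-2\kappa$ and to $0$
for $g\ge-\kappa$. Put
$$
\hat F=\id_S\times F:S\times U\to T\times\RR,\qquad
\hat Z=Z+\chi(g)\,\partial_t.
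$$
Join $\hat F$ linearly to $\id_S\times F_0$, and then to
$(\id_S\times w,0)$. Let $X$ be a relatively compact open subset of
$T\times\RR$ containing the image of this homotopy. For large $N$
the form $\ell=dg+N\,dt$ is positive on $\hat Z$ over the closure of
$X$. In particular, $\hat Z$ has no zeros there. Since
$\Img d\hat F$ contains $\partial_t$, (\ref{span}) holds for
$\hat F$ and $\hat Z$, with $\RR^{q+1}$ in place of $\RR^q$.

\

\noindent\emph{Step 1.} Let $Z'$ be an analytic vector field on
$T\times\RR$ which is $C^1$-close to $\hat Z$ on a large compact
set. Let $\psi^g$ be its flow. For $|g|<\kappa$ we have
$\hat Z=\partial_g$, so the map $(v,g)\mapsto\psi^g(v,0)$ is
$C^1$-close to the identity there. Cutting it off in the variable
$g$, we get a local diffeomorphism $\Psi$ on $X$ which is
$C^1$-close to the identity and agrees with this map for $g$ near
$0$.

The field $\tilde Z=\Psi^*Z'$ is $C^0$-close to $\hat Z$ and equals
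$\partial_g$ near $g=0$. Its orbits form a regular Haefliger
structure $\mathcal Z$ on $X$, namely the pullback under $\Psi$ of
the analytic foliation by orbits of $Z'$. The projection onto
$T\times0$ along $Z'$ is analytic. Hence, near $g=0$, the map
$(v,g)\mapsto\iota(v)$ is a chart of $\mathcal Z$. If the
approximation is close enough, then $\ell(\tilde Z)>0$, and
(\ref{span}) holds for $\hat F$ and $\tilde Z$.

It follows that $\hat F^*\mathcal Z$ is regular. Near
$S\times\partial U$ it is given by the chart $\varphi$, so it
extends by $\varphi$ to a regular structure on $O$. Pull back
$\mathcal Z$ by the homotopy from $\hat F$ to $(\id_S\times w,0)$.
This joins the new structure to the one given by $\varphi$, and the
chart near $S\times\partial U$ stays equal to $\varphi$.

\

\noindent\emph{Step 2.} It remains to compare the epimorphisms.
Trivialize the tangent bundle of $X$ by the coordinates $t,y,f,g$.
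For a vector $V$ with $\ell(V)>0$, let $P_V$ be the projection onto
$\Ker\ell$ along $V$. Then $P_{\tilde Z}$ identifies all the normal
bundles in the above homotopy with the fixed space $\Ker\ell$.

The differential of the new structure is
$P_{\tilde Z\circ\hat F}\circ d\hat F$. By (\ref{span}), the segment
from $\tilde Z\circ\hat F$ to $Y$ joins it through epimorphisms to
$P_Y\circ d\hat F$. Undoing the small perturbation of $F_0$ and
using (\ref{regY}), we arrive at $P_Y\circ A$. Here $A$ is the
regularized differential of $\id_S\times w$, with values in
$\Ker dg$. Finally, $P_V$ is an isomorphism on $\Ker dg$ for every
$V$ between $Y$ and $\partial_g$. So we can continue to
$P_{\partial_g}\circ A$, which is the original epimorphism. All
these homotopies are constant near $S\times\partial U$.
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{Main}}

We recall the graph of a Haefliger structure $\cH$ on $M$ \cite{H2}.
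Small neighborhoods of the graphs of the $\varphi_i$ in
$U_i\times\RR^q$ are glued by means of the $\gamma_{ij}$. The result
is a manifold $E$ with a foliation $\mathcal E$ of codimension $q$,
and a map $\sigma:M\to E$ with $\sigma^*\mathcal E=\cH$. The gluing
maps are locally of the form $\id\times\gamma$ with $\gamma$
analytic. So $E$ and $\mathcal E$ are analytic, although $\sigma$ is
only smooth.

\begin{proof}[Proof of Theorem \ref{main}]
Triangulate $M$ so finely that $\sigma$ maps each simplex into a
chart of $\mathcal E$. Transversality to $\mathcal E$ is an open
relation, invariant under diffeomorphisms of $M$. For such relations
Gromov's $C^0$-dense $h$-principle holds near any polyhedron of
positive codimension \cite[\S7.2]{EM3}. So, after a homotopy of
$(\sigma,A)$ which moves $\sigma$ arbitrarily little, we have
$A=d\cH$ near the $(m-1)$-skeleton.

On each $m$-simplex $\cH$ is still given by a single map to $\RR^q$.
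Apply (W) to this map. Then apply Lemmas \ref{round} and \ref{fill}
to each wrinkle. This gives a homotopy from $(\cH,A)$ to a regular
structure $\cH'$.

Let $(E',\mathcal E',\sigma')$ be the graph of $\cH'$. The map
$\sigma'$ is transverse to $\mathcal E'$. An analytic map
sufficiently $C^1$-close to $\sigma'$ is homotopic to it through
transverse maps, and it pulls $\mathcal E'$ back to an analytic
foliation.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}]
For (a), apply Theorem \ref{main} to the structure given by a
constant map $M\to\RR^q$.

For (b), let $M$ be a closed analytic $q$-manifold with a fixed
framing of $TM$. A framed Haefliger structure $\cH$ on $M$ comes
with an isomorphism $TM\to\nu\cH$. By Theorem \ref{main} with $m=q$,
it is homotopic as a framed structure to the foliation of $M$ by
points, with the fixed framing. Thus all maps $M\to\FG_q$ are
homotopic.

In particular, $\FG_q$ is connected. Taking $M=S^i\times T^{q-i}$ we
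get $\pi_i(\FG_q)=0$ for $0<i<q$. The homotopy classes of maps from
the torus $T^q$ are then in bijection with
$H^q(T^q;\pi_q(\FG_q))=\pi_q(\FG_q)$, so this group is zero as well.
\end{proof}

\section{Two-dimensional leaves: the codimension two case}
\label{two}

In this section we find a class in $H_4(\BG_2)$ on which the square
of the Euler class $\mathrm e$ of the normal bundle takes the value
$1$.

By Theorem \ref{Main}(b), $\mathrm e$ identifies $H_2(\BG_2)$ with
$\ZZ$. The space $\FG_2$ is the circle bundle of the normal bundle,
so we have the exact Gysin sequence
\begin{equation}\label{gysin}
H_4(\BG_2)\xrightarrow{\ \cap\,\mathrm e\ }H_2(\BG_2)=\ZZ
\xrightarrow{\ \tr\ }H_3(\FG_2).
\end{equation}
Put $u=\tr(1)$. We want to show $u=0$.

We begin with a homological form of the scaling argument of
\cite{GM}. In this form it is well known; cf.\ \cite{DS}.

\begin{lemma}\label{scale}
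Let $\Lambda$ be a group, $C$ a $\QQ[\Lambda]$-module and $b\ge2$ an
integer. Let $\beta$ be the automorphism of $C\rtimes\Lambda$ which
multiplies $C$ by $b$ and fixes $\Lambda$. Then $\beta_*-1$ is
invertible on the kernel of $H_*(C\rtimes\Lambda)\to H_*(\Lambda)$.
\end{lemma}

\begin{proof}
The extension splits, so the bottom row splits off its spectral
sequence. In each degree the kernel therefore has a finite
filtration whose factors are $\QQ$-linear subquotients of the spaces
$H_i(\Lambda;\bigwedge^j_\QQ C)$ with $j\ge1$. On these, $\beta_*-1$
is multiplication by $b^j-1$.
\end{proof}

Let $\cD$ be the group of germs along $(\RR/\ZZ)\times0$ of
orientation preserving analytic diffeomorphisms of
$(\RR/\ZZ)\times\RR$ of the form
$(\theta,s)\mapsto(h_s(\theta),s)$. Let $\Sigma$ be a closed
oriented surface. A homomorphism $\pi_1\Sigma\to\cD$ defines a
circle bundle over $\Sigma$. Its total space carries a Haefliger
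structure of codimension two, framed by $\partial_\theta$. The same
construction applies over $B\cD$, so we obtain a homomorphism
$$
\Phi:H_2(\cD)\to H_3(\FG_2).
$$
It is invariant under analytic substitutions $s\mapsto\psi(s)$ with
$\psi(0)=0$ and $\psi'(0)>0$, because these only change the charts.

Let $\cO$ be the ring of convergent real power series in $s$.
Identify $\RR/\ZZ$ with the circle of rays in $\RR^2$. Then
$\SL_2(\cO)\subset\cD$. For $\zeta\in H_2(\SL_2(\cO))$, let
$\eu(\zeta)\in\ZZ$ be the Euler number of the circle bundle.

\begin{lemma}\label{euler}
For every $\zeta\in H_2(\SL_2(\cO))$ we have
$\Phi(\zeta)=\eu(\zeta)\,u$.
\end{lemma}

\begin{proof}
\emph{Step 1.} Suppose that $\zeta$ is given by a homomorphism
$\pi_1\Sigma\to\SL_2(\RR)$, where $\Sigma$ has positive genus. Let
$V$ be the circle bundle and $\Lambda=\pi_1V$, so that
$V\simeq B\Lambda$.

The zero section of the associated flat plane bundle carries a
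Haefliger structure whose class in $H_2(\BG_2)$ is $\eu(\zeta)$. Its
pullback to $V$, with the tautological framing, represents
$\eu(\zeta)u$. Push $V$ radially off the zero section. The structure
becomes the one defined by the linear action on $\RR^2\setminus0$,
with the radial framing. On the universal cover of $\RR^2\setminus0$
use the coordinates $\theta$ and $y=-\log(\text{radius})$. Then
$\Lambda$ acts by maps
\begin{equation}\label{twist}
(\theta,y)\mapsto\big(h(\theta),\ y+c_h(\theta)\big),\qquad
h\in\Lambda,
\end{equation}
with analytic functions $c_h$. The class $\Phi(\zeta)$ comes from
the same action with all $c_h$ replaced by $0$. In both cases the
framing is homotopic to the one given by $\partial_y$.

Let $C$ be the space of analytic functions of $\theta\in\RR$, acting
on the plane by translations in $y$. The group $C\rtimes\Lambda$
acts analytically on the plane and preserves $\partial_y$. Since the
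plane is contractible, this gives a map
$B(C\rtimes\Lambda)\to\FG_2$. The automorphism $\beta$ with $b=2$ is
conjugation by $(\theta,y)\mapsto(\theta,2y)$, so it does not change
the homotopy class of this map. By Lemma \ref{scale}, the induced
map on $H_3$ factors through $H_3(\Lambda)$. Our two actions are
sections of $C\rtimes\Lambda\to\Lambda$. Hence they give the same
class, and $\Phi(\zeta)=\eu(\zeta)u$.

\

\noindent\emph{Step 2.} We show that $H_2(\SL_2(\cO))$ is generated
by the images of $H_2(\SL_2(\RR))$ and of $H_2(\cO^\times)$, where
$\cO^\times$ is the diagonal subgroup. The argument is the usual one
with configurations on the projective line, as in \cite{DS}.

Let $L_i$ be the free abelian group on the $(i+1)$-tuples of points
of $\PP^1(\cO)$ with distinct images in $\PP^1(\RR)$. As $\RR$ is
infinite, $L_*$ is a resolution of $\ZZ$. So there is a spectral
sequence
$$
E^1_{ij}=H_j(\SL_2(\cO);L_i)\ \Longrightarrow\ H_{i+j}(\SL_2(\cO)).
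$$
The analogous sequence for $\RR$ is a retract of it. Denote the
complementary summand by $\bar E$.

The action is transitive on points and on pairs, with stabilizers
$\cO\rtimes\cO^\times$ and $\cO^\times$. These two groups have the
same homology, by Lemma \ref{scale} applied to the inner
automorphism given by $\diag(2,1/2)$. The orbits of triples
correspond to $\cO^\times/(\cO^\times)^2=\{\pm1\}$, just as for
$\RR$. Thus $\bar E^1_{20}=0$.

Next, $\bar E^1_{11}=\bar E^1_{01}=1+s\cO$. Interchanging the two
points of a pair inverts the diagonal subgroup, so the differential
between these groups is $v\mapsto v^{\pm2}$. It is injective, and
$\bar E^2_{11}=0$. In total degree two only a quotient of
$\bar E^1_{02}\subset H_2(\cO^\times)$ remains, as required.

\

\noindent\emph{Step 3.} Since $\cO^\times=\{\pm1\}\times\exp(\cO)$,
we have $H_2(\cO^\times)=\bigwedge^2_\QQ\cO$. By Steps 1 and 2 it is
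enough to prove $\Phi(\alpha\wedge\psi)=0$ for $\alpha,\psi\in\cO$
with $\psi(0)=0$. (These classes have Euler number zero.)

Such a $\psi$ is a difference of two series which vanish at $0$ and
have positive derivative there. By additivity and invariance under
substitutions, we may assume $\psi=s$. The substitution $s\mapsto2s$
gives, for every $\gamma\in\cO$,
$$
\Phi\big(\gamma(s)\wedge s\big)=\Phi\big(\gamma(2s)\wedge2s\big)
=\Phi\big(2\gamma(2s)\wedge s\big).
$$
So it suffices to solve $2\gamma(2s)-\gamma(s)=\alpha(s)$. For the
coefficients this equation reads
$$
(2^{j+1}-1)\gamma_j=\alpha_j,\qquad j=0,1,2,\ldots.
$$
The solution converges because $|\gamma_j|\le|\alpha_j|$.
\end{proof}

The family of flat bundles in the next proof is a variant of the one
by which Thurston made the Godbillon--Vey number vary \cite{T1}.

\begin{lemma}\label{torsion}
For every integer $b\ge2$ we have $(b^2-1)u=0$.
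\end{lemma}

\begin{proof}
The universal cover $G$ of $\SL_2(\RR)$ acts on the line covering
the circle of rays. It contains the translations
$R_s:\theta\mapsto\theta+s$. Choose $k_1,k_2\in G$ over two
hyperbolic matrices which do not commute. The images of $1-\Ad k_1$
and $1-\Ad k_2$ are distinct planes in $\mathfrak{sl}_2(\RR)$, so
they span it. By the implicit function theorem,
$$
R_s=[h_1(s),k_1]\,[h_2(s),k_2]
$$
for small $s$, with $h_1,h_2$ analytic in $s$. Now write
$R_s=(R_{s/n})^n$ with $n$ large. We obtain a compact oriented
surface $\Sigma'$ with one boundary circle, and homomorphisms
$\rho_s:\pi_1\Sigma'\to G$ which send the boundary loop to $R_s$ and
are analytic in $s\in(-1,b+1)$.

Consider the following two actions of $\pi_1\Sigma'$ on $\RR/\ZZ$:
$$
\theta\mapsto\rho_s(h)(\theta),\qquad
\theta\mapsto b^{-1}\rho_{bs}(h)(b\theta),\qquad h\in\pi_1\Sigma'.
$$
In both of them the boundary loop acts by $\theta\mapsto\theta+s$.
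So they glue to a family of flat circle bundles over the double of
$\Sigma'$, analytic in $s$ on a neighborhood of $[0,1]$. The germs
of this family at $s=0$ and at $s=1$, the latter translated to $0$,
define classes $\zeta_0,\zeta_1\in H_2(\cD)$. The total space of the
family over $[0,1]$, with the charts $(\theta,s)$, is a cobordism of
framed Haefliger structures. Therefore
$\Phi(\zeta_0)=\Phi(\zeta_1)$.

The four halves of $\zeta_0$ and $\zeta_1$ have the same boundary
monodromy in $\cD$. Regluing them, we get
$\zeta_1-\zeta_0=\zeta'-\zeta''$, where $\zeta'$ is made of the two
first halves and $\zeta''$ of the two second halves.

The class $\zeta'$ comes from $\SL_2(\cO)$. It is glued from
$\rho_{1+s}$ and $\rho_s$, whose boundary values in $G$ differ by
one full turn. So $\eu(\zeta')=\epsilon$, where $\epsilon=\pm1$
depends only on the orientation conventions. By Lemma \ref{euler},
$\Phi(\zeta')=\epsilon u$.

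Likewise, $\rho_{b+bs}$ and $\rho_{bs}$ glue to a class in
$H_2(\SL_2(\cO))$ of Euler number $\epsilon b$. The map
$\theta\mapsto b\theta$ exhibits the circle bundle of $\zeta''$ as a
$b$-fold cover of the circle bundle of this class, and the framed
Haefliger structure on the cover is the pullback. By Lemma
\ref{euler} again, $\Phi(\zeta'')=b\cdot\epsilon bu$. Since
$\Phi(\zeta')=\Phi(\zeta'')$, the lemma follows.
\end{proof}

\begin{corollary}\label{square}
There is a class in $H_4(\BG_2)$ on which $\mathrm e^2$ takes the
value $1$.
\end{corollary}

\begin{proof}
We have $(2^2-1)\ZZ+(3^2-1)\ZZ=\ZZ$. So Lemma \ref{torsion} gives
$u=0$, and (\ref{gysin}) gives the class.
\end{proof}

\section{Two-dimensional leaves: the general case}

Let $\beta_n\in H_{2n}(B\SO(2))$ be the class of $\CC P^n$.

\begin{lemma}\label{heis}
For every even $n\ge2$, the image of $\beta_n$ in
$H_{2n}(B\SO(2n-2))$ comes from $H_{2n}(\BG_{2n-2})$.
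\end{lemma}

\begin{proof}
For $n=2$ this is Corollary \ref{square}. For $n\ge4$ we have
$n+2\le2n-2$, so it is enough to work in codimension $n+2$. Let
$\Pi$ be the group of analytic diffeomorphisms of $\RR^n\times\CC$
of the form
$$
(x,v)\mapsto\big(x+p,\ \exp(2\pi i(r\cdot x+c))\,v\big),\qquad
p,r\in\QQ^n,\quad c\in\QQ/\ZZ.
$$
The action defines a map $B\Pi\to\BG_{n+2}$. Its normal bundle is
the sum of a trivial bundle and a complex line bundle $\mathcal L$.
We have to show that the classifying map of $\mathcal L$ is onto on
$H_{2n}$.

The circle bundle of $\mathcal L$ is the classifying space of the
rational Heisenberg group, obtained by letting $c$ range over $\QQ$.
This group is nilpotent and uniquely divisible, so its reduced
homology groups are $\QQ$-vector spaces. By the Serre spectral
sequence, so are the relative groups $H_*(B\SO(2),B\Pi)$. Hence the
cokernel of $H_{2n}(\Pi)\to H_{2n}(B\SO(2))=\ZZ$ is torsion free.

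The elements with $p,r\in\ZZ^n$ and $c=0$ form a subgroup
$\ZZ^{2n}\subset\Pi$, whose preimage is the integral Heisenberg
group. On this subgroup $c_1(\mathcal L)$ is, up to sign, the
standard symplectic class. So $c_1(\mathcal L)^n$ takes the value
$\pm n!$ on the torus $B\ZZ^{2n}$. The cokernel is therefore finite,
and hence zero.
\end{proof}

\begin{lemma}\label{onto}
For $q\ge2$ the map $H_{q+2}(\BG_q)\to H_{q+2}(B\SO(q))$ is onto.
\end{lemma}

\begin{proof}
We use three standard facts about $B\SO(q)$; see \cite{Br,MS}. All
torsion in its homology has order two. Its cohomology modulo $2$
injects into that of the finite subgroup of diagonal matrices. Its
integral cohomology modulo torsion is the ring of Weyl invariants in
the cohomology $\ZZ[x_1,\ldots,x_r]$ of $B\SO(2)^r$, where
$r=\lfloor q/2\rfloor$.

By the first fact, every torsion class is the Bockstein of a class
modulo $2$. By the second, it comes from the diagonal subgroup. This
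subgroup acts analytically on $\RR^q$, so every torsion class comes
from $\BG_q$.

The invariants form a direct summand of $\ZZ[x_1,\ldots,x_r]$. So,
modulo torsion, $H_{q+2}(B\SO(q))$ is generated by the images of the
classes
$$
\beta_{n_1}\times\cdots\times\beta_{n_r},\qquad
2(n_1+\cdots+n_r)=q+2.
$$
There are none if $q$ is odd. Let $q=2r$, so that $\sum n_i=r+1$. In
every monomial of an invariant polynomial the exponents all have the
same parity, and $r$ odd numbers cannot add up to $r+1$. Thus the
image of such a class is torsion unless all the $n_i$ are even.

Suppose that they are all even and that $j\ge1$ of them are nonzero.
Take the product of the $j$ cycles given by Lemma \ref{heis}. Its
codimension is
$$
\sum_{n_i>0}(2n_i-2)=q+2-2j\le q.
$$
After multiplying by a trivial structure of codimension $2j-2$, we
get a class in $H_{q+2}(\BG_q)$ with the required image.
\end{proof}

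\begin{proof}[Proof of Theorem \ref{MAIN}]
Let $\tau$ be the plane field. We may assume that $M$ is connected.
Its dimension is $q+2$ with $q\ge2$. Let $\nu:M\to B\SO(q)$ classify
$TM/\tau$, and put $\pi=\pi_{q+1}(\FG_q)$.

By Theorem \ref{Main}(b), the fibration $\BG_q\to B\SO(q)$ has a
primary obstruction $o\in H^{q+2}(B\SO(q);\pi)$. The only
obstruction to lifting $\nu$ is
$$
\nu^*o=\langle o,\nu_*[M]\rangle\in H^{q+2}(M;\pi)=\pi.
$$
The class $o$ pulls back to zero on $\BG_q$, and $\nu_*[M]$ comes
from $\BG_q$ by Lemma \ref{onto}. So the obstruction vanishes.

A lift of $\nu$ gives a Haefliger structure $\cH$ on $M$ with
$\nu\cH\cong TM/\tau$. Its local maps can be taken smooth, by
approximating the section of its graph. Together with the projection
$TM\to TM/\tau$ it is a formal foliation, and Theorem \ref{main}
applies.
\end{proof}

\end{document}
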